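\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\usepackage[parfill]{parskip}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\psl}{\mathrm{PSL}_2\R}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Teich}{Teich}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
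\numberwithin{equation}{section}

\title[Simple closed curves detect discreteness]{Simple closed curves detect discreteness of surface group representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a representation of a closed genus-$g$ surface group into $\psl$ with Euler number $0<|e|\leq 2g-4$ has discrete image if and only if the traces of simple closed curves form a discrete set. This is also equivalent to having a closed mapping class group orbit and no almost parabolic simple closed curve. When $|e|=2g-3$, the latter condition forces the image to be discrete or arithmetic. The main step shows that these conditions make the isomonodromic leaves of branched hyperbolic structures algebraic.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{A story of simple curves and closed orbits}
Let $S$ be a closed oriented surface of genus $g\geq 2$. The components of the character variety $\chi(S,\psl)$ are labelled by the Euler number $|e|\leq 2g-2$, and the two extremal ones consist of Fuchsian representations~\cite{goldman-components}. In the other components with $e\neq0$, the image of a representation is either dense or a cocompact lattice. In the second case, its orbit under the mapping class group $\Mod(S)$ is closed. This article is about the converse.

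We call \emph{simple trace spectrum} of a representation $\rho\colon\pi_1S\to\psl$ the set
\[
\mathcal T(\rho)=\big\{|\Tr\rho(c)| : c\text{ is a simple closed curve on }S\big\}.
\]
Multiplicities are ignored and the trivial curve is allowed. We say that $\mathcal T(\rho)$ is \emph{discrete} if it meets every bounded interval in a finite set. We say that $\rho$ has a \emph{gap} if there is $\delta>0$ such that $\big||\Tr\rho(c)|-2\big|\geq\delta$ for every simple closed curve $c$ with $\rho(c)\neq1$.

\begin{thma}[Section~\ref{sec:conclusion}]\label{thm:A}
For a representation $\rho\colon\pi_1S\to\psl$ with $0<|\eu(\rho)|\leq 2g-4$, the following conditions are equivalent.
\begin{enumerate}
\item The image of $\rho$ is discrete.
\item The simple trace spectrum of $\rho$ is discrete.
\item The $\Mod(S)$-orbit of $[\rho]$ is closed and $\rho$ has a gap.
\end{enumerate}
\end{thma}

Simple closed curves are sparse in $\pi_1S$, and they do miss other features of a representation. For instance, they do not detect injectivity~\cite{mann}. Nor do they detect discreteness on surfaces with boundary. The holonomy of a hyperbolic torus with one cone point of angle $\beta\in(0,2\pi)\setminus\pi\mathbb Q$ has dense image and discrete simple trace spectrum (see~\cite{goldman-torus}).

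Theorem~\ref{thm:A} is motivated by Goldman's problem of recognizing dense orbits~\cite[Problem~2.7]{goldman-conjectures} and by the question of Faraco and Maret on orbit closures in genus two~\cite[Question~1.3]{faraco-maret}. Finite orbits were classified in~\cite{bgmw}, and orbit closures of Deroin--Tholozan representations in~\cite{bfm}. For the non-compact components considered here, work on orbits has mostly concerned almost every representation: ergodicity was studied by March\'e--Wolff in genus two~\cite{marche-wolff}, by Lin in Euler number zero~\cite{lin}, and by Wan for small Euler numbers~\cite{wan}. Theorem~\ref{thm:A} applies to each individual representation, whatever its kernel and the torsion in its image.

In Euler number $\pm(2g-3)$, which includes the components studied in~\cite{faraco-maret}, a second possibility appears.

\begin{thma}[Section~\ref{sec:conclusion}]\label{thm:B}
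Suppose that $\rho$ has Euler number $\pm(2g-3)$, a closed orbit, and a gap. If its image is not discrete, then it has a finite-index subgroup conjugate into a projection of an irreducible arithmetic lattice of $(\psl)^r$, with $r\geq2$. Moreover, some Galois conjugate of $\rho$ is conjugate in $\mathrm{PSL}_2\C$ to a real representation with Euler number $1$. When $g=2$, this Galois conjugate is also conjugate to the image of $\rho$ by the hyperelliptic involution.
\end{thma}

\subsection{Algebraic isomonodromic leaves}
Suppose that $1\leq\eu(\rho)\leq 2g-3$. The branched hyperbolic structures with holonomy $[\rho]$ form a complex manifold $\hol^{-1}([\rho])$, the \emph{isomonodromic leaf} of $\rho$, which maps to the moduli space of curves $\M_g$. Both theorems above rest on the next one.

\begin{thma}[Theorem~\ref{thm:algebraic} and Propositions~\ref{prop:diam-gap} \&~\ref{prop:diam-spectrum}]\label{thm:C}
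Suppose that $\rho$ has a closed orbit and a gap, or that $\mathcal T(\rho)$ is discrete and $\eu(\rho)\leq 2g-4$. Then the image of $\hol^{-1}([\rho])$ in $\M_g$ is a closed algebraic subvariety.
\end{thma}

This is reminiscent of Smillie's theorem that closed Teichm\"uller discs have finite area. In Hodge-theoretic terms, the leaf is a non-abelian Noether--Lefschetz locus. Engel and Tayou proved the algebraicity of such loci for a class of \emph{integral} local systems~\cite{engel-tayou}, whereas Theorem~\ref{thm:C} has no arithmetic hypothesis. The closest work is that of Hu and Zuo~\cite{hu-zuo}, who deduce discreteness from algebraicity using the theorem of Corlette--Simpson~\cite{corlette-simpson}. We claim no novelty for that step, which Section~\ref{sec:discreteness} proves in the form we need. Our contribution is to reach algebraicity from conditions on curves and orbits.

\subsection{Ideas behind the proofs}
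Assume that $\rho$ has dense image and satisfies (2) or (3). We proceed in four steps.
\begin{enumerate}
\item We realize $\rho$ as the holonomy of a branched hyperbolic structure, by minimizing the length of an equivariant spine.
\item We cover the structures of bounded diameter by finitely many Hurwitz spaces of coverings of discs. Each has finite volume in a projective compactification of $\M_g$.
\item We bound the diameter along the whole leaf. Bishop's extension theorem then shows that the leaf is algebraic.
\item By Corlette--Simpson, $\rho$ comes from a curve or from a polydisk. The first case gives discreteness. The second reduces to the first when there are at least two branch points, because distinct points of a curve of positive genus are never linearly equivalent.
\end{enumerate}

\subsection{What remains to be done}
We do not obtain a complete classification of orbit closures. In particular, we do not prove that a dense image forces a dense orbit, we do not treat Euler number zero, and we do not decide when the second possibility in Theorem~\ref{thm:B} occurs. The following question seems a natural next step.

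\begin{question}
Does each half of Condition (3) in Theorem~\ref{thm:A} imply discreteness by itself?
\end{question}

\subsection{Organization of the paper}
Section~\ref{sec:background} collects the facts we need on orbits and branched structures. Step (1) occupies Section~\ref{sec:geometrization}, Steps (2) and (3) occupy Section~\ref{sec:leaves}, and Step (4) is carried out in Section~\ref{sec:discreteness}.

\section{Background}\label{sec:background}
\subsection{Representations and their orbits}
We write $\pi=\pi_1S$, $G=\psl$, and $\Gamma=\rho(\pi)$. Conjugating by a reflection if needed, we assume from now on that $e=\eu(\rho)>0$, and we set $n=2g-2-e$.

\begin{fact}\label{fact:basic}
The group $\Gamma$ is non-elementary, and it is either dense or a cocompact lattice. Its centralizer in $G$ is trivial. Given finitely many generators of $\pi$ and $D>0$, the points of $\HH$ that all of them move by at most $D$ form a compact set.
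\end{fact}

Indeed, the real Euler class vanishes on elementary groups and on virtually free groups, and an unbounded set of such points would produce a fixed point at infinity.

By Baire's theorem, a closed orbit is discrete. So the orbit of $[\rho]$ is closed if and only if it meets every compact set in finitely many points.

\begin{lem}\label{lem:closed}
If $\mathcal T(\rho)$ is discrete, then the orbit of $[\rho]$ is closed.
\end{lem}
\begin{proof}
Remove a disc from $S$ and lift representations to $\mathrm{SL}_2\R$. The trace algebra of the resulting free group is generated by finitely many simple closed curves, as one sees by resolving crossings with the trace identity. Along a bounded part of the orbit, their traces take finitely many values. An irreducible real representation is determined by its character up to conjugation in $\mathrm{GL}_2\R$, and the lemma follows.
\end{proof}

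\begin{lem}\label{lem:torsion}
If the orbit of $[\rho]$ is closed and $c$ is a simple closed curve with elliptic image, then $\rho(c)$ has finite order.
\end{lem}
\begin{proof}
The images of $\rho$ by powers of the Dehn twist along $c$ are bounded, so they fall into finitely many conjugacy classes. Suppose that $c$ is non-separating and let $b$ cross it once. Then $|\Tr\rho(bc^k)|=|A\cos(k\theta/2+\phi)|$, where $A\geq2$ and $\theta$ is the angle of $\rho(c)$. Finiteness forces $\theta\in\pi\mathbb Q$.

Suppose that $c$ separates. Neither side of $c$ has abelian image, since $\rho(c)\neq1$. So no non-trivial rotation about the center of $\rho(c)$ commutes with the image of a side. A conjugation between the $k$-th and $l$-th twists centralizes the image of the first side, hence is trivial. Then $\rho(c)^{k-l}$ centralizes the image of the second side, hence is trivial too.
\end{proof}

\subsection{Branched hyperbolic surfaces}
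\subsubsection{Developing maps}
A \emph{branched hyperbolic structure} $X$ with holonomy $\rho$ is a complex structure on $S$ together with a $\rho$-equivariant holomorphic map $\dev\colon\widetilde X\to\HH$. The pulled-back metric has area $2\pi e$ and $n$ branch points counted with multiplicity. The line bundle $\dev^*T_\HH$ descends to $X$ with degree $-e$. The complex structure and the branch divisor determine the metric, and therefore $[\rho]$~\cite{troyanov}. We refer to~\cite[Section~2]{faraco-maret} for details.

A non-elementary representation of the fundamental group of a compact Riemann surface admits a unique equivariant harmonic map to $\HH$~\cite{corlette}. In particular, $\dev$ is determined by $\rho$ and the complex structure.

\subsubsection{Moving branch points}
Suppose that the branch points $p_1,\dots,p_n$ are simple. Choose lifts $\tilde p_i$ and call $z_i=\dev(\tilde p_i)$ their \emph{positions}. A short segment from $z_i$ has two lifts starting at $p_i$. Cutting along both and regluing the lips the other way moves $z_i$ to the end of the segment and preserves the holonomy~\cite{tan}.

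\begin{fact}[{\cite[Appendix]{cdf}}]\label{fact:leaf}
If non-empty, $\hol^{-1}([\rho])$ is a complex manifold of dimension $n$, over which the Riemann surfaces and developing maps vary holomorphically. Outside a hypersurface, all branch points are simple and $(z_1,\dots,z_n)$ are local coordinates.
\end{fact}

We call $X$ \emph{generic} if its branch points are simple and if $z_i=\gamma z_j$, with $\gamma\in\Gamma$, implies $i=j$ and $\gamma=1$. The non-generic structures lie in countably many hypersurfaces.

Let $\Lambda_\rho$ be the image of the injective map $\hol^{-1}([\rho])\to\Teich(S)$. By the Schwarz lemma, developing maps are $1$-Lipschitz for the uniformizing metric. Fact~\ref{fact:basic} and Montel's theorem then show that this map is proper. So $\Lambda_\rho$ is closed and analytic, of pure dimension $n$. The same bound shows that the classes $[\rho']$ for which $\Lambda_{\rho'}$ meets a given compact set stay bounded. We record the consequence.

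\begin{fact}\label{fact:locally-finite}
If the orbit of $[\rho]$ is closed, then the sets $\Lambda_{\rho'}$, indexed by this orbit, form a locally finite family. The image of $\Lambda_\rho$ in $\M_g$ is then closed and analytic.
\end{fact}

\section{Geometrization through shortest nets}\label{sec:geometrization}
\subsection{Overview}
This section shows that the leaves we want to study are non-empty.

\begin{thm}\label{thm:geometrization}
If $\rho$ has positive Euler number, dense image, and a closed orbit, then it is the holonomy of a branched hyperbolic structure.
\end{thm}

Deroin--Tholozan~\cite{deroin-tholozan} geometrize all representations with $e=2g-3$, and Lin~\cite{lin} those that are hyperbolic on all simple closed curves. Both minimize an energy. We minimize a length instead, in the spirit of the minimal spines of~\cite{mnpr}. We first treat representations that kill no non-separating simple closed curve (Section~\ref{sec:nets}), and then restore the missing handles (Section~\ref{sec:handles}).

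\subsection{Shortest nets}\label{sec:nets}
\begin{defn}
A \emph{net} is a finite graph $N\subset S$ whose complementary components (\emph{faces}) are open discs, together with a $\rho$-equivariant map $f\colon\widetilde N\to\HH$ that is geodesic on edges. Here $\widetilde N$ is the preimage of $N$ in $\widetilde S$. Its \emph{length} is the sum over the edges of $N$ of the lengths of their images. Edges of length zero are called \emph{null}.
\end{defn}

\begin{prop}\label{prop:nets}
If $\rho$ has positive Euler number and a closed orbit, and kills no non-separating simple closed curve, then it is the holonomy of a branched hyperbolic structure.
\end{prop}
\begin{proof}
Any net can be made trivalent with one face without increasing its length. There are finitely many such graphs up to homeomorphism. A minimizing sequence can thus be seen as a sequence of maps of a single graph, equivariant under bounded representations in the orbit of $[\rho]$. Since the orbit is closed, Fact~\ref{fact:basic} provides a shortest net.

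In a shortest net, \emph{every non-null edge has the same face on both sides}, because it could otherwise be deleted. Each face has a boundary loop in $\HH$, in which we collapse the null sides.

\begin{claim}\label{claim:angle}
In a shortest net, two consecutive sides of a face make an angle of at least $2\pi/3$, unless they are the two sides of the same end of an edge.
\end{claim}
\begin{proof}
Otherwise, pick a point close to the corner on each side. Inside the face, join these two points and the corner by a Steiner tripod, and delete the two initial segments. The result is a shorter net.
\end{proof}

\begin{claim}
There is a shortest net in which the boundary loop of each face is constant, or an embedded polygon, or a \emph{bigon}, meaning the two sides of one edge paired by an element of $\ker\rho$.
\end{claim}
\begin{proof}
Suppose that distinct points $x,y$ of a boundary loop have the same image. Joining them by a null edge across the face gives another shortest net. If $x$ is interior to a side, the two halves of that side now border different faces. The same must hold for the opposite side of the edge, so $y$ is the point opposite to $x$. The isometry pairing these two sides then fixes $f(x)$. It is either trivial or a rotation, and the second case occurs for at most one point of each edge.

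Subdivide the edges at these finitely many points. Then join corners with the same image by null edges as long as possible. This terminates, since each step splits a face into two faces with fewer non-null sides. The only coincidences left are between two sides with trivial pairing. Their endpoints have the same images, so they form a bigon.
\end{proof}

Take a regular neighborhood of the union of the vertices, the null edges and the constant faces, and call its components \emph{ghosts}. The holonomy of a ghost fixes a point of $\HH$. If a ghost had positive genus, two curves in it crossing once would generate a finite cyclic image by Lemma~\ref{lem:torsion}. Some simple closed curve of the one-holed torus they span would then be non-separating and killed by $\rho$. So all ghosts are planar.

Each component of the complement of the ghosts comes from one face. A bigon gives an annulus. A polygon $F$ gives a closed hyperbolic cone surface $X_F$, obtained by gluing its sides, with discs removed around the vertices. The signed areas of the polygons add up to $2\pi e$, so there is at least one polygon.

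\begin{claim}
There are no bigons.
\end{claim}
\begin{proof}
The core of a bigon's annulus is killed by $\rho$, so it separates $S$. If one side contains no polygon, it is a tree of planar ghosts and separating annuli, hence a disc. Deleting the edge of the bigon and everything in this disc shortens the net.

So both sides contain polygons. Delete the edge and cap off the two sides, to get closed surfaces $S_1,S_2$ with nets $N_1,N_2$. The translates of a polygon $F$ under the holonomy of $X_F$ cover $\HH$, because geodesic segments avoiding the images of the cone points lift to $X_F$. Hence $f(\widetilde N_2)$ is connected and unbounded, and it meets a polygon bounded by $f(\widetilde N_1)$. It follows that some points $x_1\in\widetilde N_1$ and $x_2\in\widetilde N_2$ have the same image. Drag the two capping discs next to $x_1$ and $x_2$, form the connected sum there, and join the nets by null edges. This gives a shorter net for a representation in the orbit of $\rho$, hence for $\rho$.
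\end{proof}

\begin{claim}
There is only one polygon.
\end{claim}
\begin{proof}
Otherwise, a ghost is adjacent to two polygons $F_1\neq F_2$. Cut it along a simple arc joining a corner of $F_1$ to a corner of $F_2$, and use a spine of the cut ghost as the new null edges. This gives a shortest net in which $F_1$ and $F_2$ have merged.

A lift of the arc joins two boundary components $\ell_1,\ell_2$ of a lifted ghost, mapped to a point $w\in\HH$. Let $D_i$ be the set of directions at $w$ of the edges crossing $\ell_i$. By sliding the ends of the arc along the boundary, we can make any edge crossing $\ell_1$ consecutive to any edge crossing $\ell_2$. So $D_1$ and $D_2$ are at least $2\pi/3$ apart by Claim~\ref{claim:angle}.

Each $D_i$ also contains two directions at least $2\pi/3$ apart. If the corresponding boundary circle meets at least two ends of edges, this is Claim~\ref{claim:angle}. If it meets only one, then $D_i$ is invariant under the rotation by an interior angle of $F_i$, which is non-trivial. We have found four directions pairwise at least $2\pi/3$ apart, which is absurd.
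\end{proof}

The polygon $F$ is positively oriented since $e>0$. It remains to put the ghosts back into $X_F$. We use slits, as in~\cite[Section~5]{faraco-maret}. A ghost with one boundary circle is a disc, and its cone angle is already a multiple of $2\pi$. Consider a ghost with $m\geq2$ boundary circles, and join an interior point to them by disjoint arcs. The end of each arc determines a radial direction at a cone point of $X_F$. Slide these ends until the $m$ directions, developed along the arcs, coincide. Cut short slits of equal length in these directions, and glue each slit's right lip to the next slit's left lip, in the cyclic order of the arcs.

The $m$ cones become a sphere with $m$ holes, over which the developing map extends with branch points. Both this sphere and the ghost retract onto their boundary together with $m$ arcs, along which the holonomies agree. We have built a branched hyperbolic structure with holonomy $\rho$.
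\end{proof}

\subsection{Restoring handles}\label{sec:handles}
\begin{proof}[Proof of Theorem~\ref{thm:geometrization}]
Suppose that $\rho$ kills a non-separating simple closed curve. Cutting and capping gives a surface $S_0$ of smaller genus, and $\rho$ factors through $\pi_1S_0*\Z$. We write $\rho=\rho_0*t$, where $t\in G$ is the image of the generator of $\Z$. The Euler numbers of $\rho$ and $\rho_0$ agree. Sliding the feet of the handle multiplies $t$ on either side by arbitrary elements of the image of $\rho_0$, without changing the orbit of $[\rho]$.

The orbit of $[\rho_0]$ is closed. Indeed, suppose that pairwise non-conjugate representations $\rho_k$ in this orbit converge. The limit has dense or cocompact image, so there is a compact set $K$ with $\rho_k(\pi_1S_0)K=G$ for all large $k$. Sliding feet, we find representations $\rho_k*t_k$ in the orbit of $[\rho]$ with $t_k\in K$, which contradicts closedness.

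By iterating, we write $\rho=\rho_0*t_1*\dots*t_r$, where Proposition~\ref{prop:nets} applies to $\rho_0$. We add the handles one at a time. Let $X$ have holonomy $\rho'$ and let $t\in G$. Since $\dev$ is surjective, there are regular points $\tilde x,\tilde y$ with $\dev(\tilde y)=t\dev(\tilde x)$, and only countably many $\tilde x$ are excluded. If their projections to $X$ are distinct, cut short slits at these points whose images correspond under $t$, and glue them crosswise. The result has holonomy $\rho'*t$.

If $X$ has a branch point, the projections can be made distinct: near that point, there are two choices of $\tilde x$ with the same image and different projections. If $X$ has none, then $\rho'$ is Fuchsian, and the projections are distinct for general $\tilde x$ as soon as $t$ is outside the image of $\rho'$. When $\rho_0$ is Fuchsian, some $t_i$ has this property because $\Gamma$ is dense. We add that handle first, which creates branch points, and then all the others.
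\end{proof}

\section{Algebraicity of isomonodromic leaves}\label{sec:leaves}
\subsection{Overview}
Throughout this section, $n\geq1$, the orbit of $[\rho]$ is closed, and all structures have holonomy in this orbit. We build local models for structures of bounded diameter (Section~\ref{sec:charts}) and deduce an algebraicity criterion (Section~\ref{sec:bishop}). We then bound the diameter (Section~\ref{sec:diameter}).

\subsection{Hurwitz charts}\label{sec:charts}
Bounded diameter does not prevent the complex structure from degenerating, since branch points may collide or approach fixed points of elliptic elements. The following models cover all these degenerations at once.

\begin{defn}
A \emph{Hurwitz chart} consists of:
\begin{itemize}
\item a polydisc $\Delta=\prod_iB(w_i,r)\subset\HH^n$;
\item a finite union $\Theta\subset\Delta$ of hypersurfaces $\{z_i=\gamma z_j\}$ with $\gamma\in\Gamma$;
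\item a connected finite covering $U\to\Delta\setminus\Theta$, carrying a holomorphic family of structures with simple branch points and locally constant holonomy, whose positions are given by the covering map.
\end{itemize}
The \emph{core} of the chart is the part of $U$ over $\Delta'=\prod_iB(w_i,r/4)$.
\end{defn}

\begin{prop}\label{prop:charts}
For every $D>0$, the cores of finitely many Hurwitz charts contain, up to change of marking, all generic structures of diameter at most $D$.
\end{prop}
\begin{proof}
Give such a structure $X$ a Delaunay triangulation whose vertices are the branch points (see~\cite{delaunay}). Its edges have length at most $2D$. Moreover, \emph{two vertices of $\widetilde X$ at distance $d$ are joined by a path of edges of length at most $d$ each}. Indeed, whenever the geodesic between them passes from one Voronoi cell to another, the centers of the two cells lie on an empty circle of radius at most $d/2$.

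There are finitely many triangulations with $n$ vertices up to homeomorphism. Fix one of them, $\tau$, along with lifts of its vertices. Fixed generators of $\pi$ are then represented by edge paths of bounded length. Since the orbit is closed, we can normalize the holonomy to be one of finitely many representations $\rho\circ\phi$, with $\phi$ an automorphism of $\pi$. We fix one and call it $\rho$. By Fact~\ref{fact:basic}, the positions lie in a compact subset of $\HH^n$. It is therefore enough to treat the structures whose positions are close to a given $w=(w_1,\dots,w_n)$.

The point $w$ assigns a position in $\HH$ to each vertex of the lifted triangulation. Call an edge \emph{short} if its endpoints get the same position, and call \emph{clusters} the components of the graph formed by all vertices and the short edges. A cluster $K$ has a single position $w_K$. Its stabilizer $\pi_K$ is generated by conjugates of simple closed curves, and $C_K=\rho(\pi_K)$ fixes $w_K$. By Lemma~\ref{lem:torsion}, $C_K$ is finite and cyclic. Let $5r$ be the smallest distance between the positions of the endpoints of an edge that is not short. This defines $\Delta$ and $\Delta'$.

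Suppose that the positions of $X$ lie in $\Delta'$. Edges that are not short have length greater than $4r$, so distinct clusters are more than $4r$ apart. If $d(y,K)<2r$, then a branch point closest to $y$ lies in $K$, and the segment joining them develops isometrically. Hence
\[
\big|d(\dev(y),w_K)-d(y,K)\big|<r/4 .
\]
The sets
\[
W_K=\{y\in\widetilde X: d(y,K)<2r,\ d(\dev(y),w_K)<r\}
\]
are thus pairwise disjoint and contain all the branch points, and $\dev$ induces a proper holomorphic map
\begin{equation}\label{eq:cover}
W_K/\pi_K\longrightarrow B(w_K,r)/C_K .
\end{equation}
This is a finite branched covering of a disc. Its branch values are the center, if $C_K\neq1$, and the images of the branch points in $K$. Let $\Theta\subset\Delta$ be the set of positions for which two of these values coincide for some $K$. It has the required form, and it avoids the positions of generic structures.

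Given a point of $\Delta\setminus\Theta$, there are finitely many coverings with the corresponding branch values, with the ramification type of~\eqref{eq:cover}, and identified with~\eqref{eq:cover} along the boundary. By Hurwitz's classical construction, they form a holomorphic family over a finite covering of $\Delta\setminus\Theta$. Do this for all clusters, glue the rest of $X$ back in, and keep the component $U$ containing $X$. Along $U$, the structures vary by movements of branch points, so this is a Hurwitz chart.

Finally, only finitely many such charts are needed near $w$. The positions in $\Delta'$ for which all triangles of $\tau$ are positively oriented form an open semi-algebraic set, which has finitely many components. Over a component $\Omega$, gluing the triangles gives a continuous family of structures. As $\Omega\setminus\Theta$ is connected, all the structures $X$ under consideration with positions in $\Omega$ belong to the same chart.
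\end{proof}

\begin{cor}\label{cor:move}
A branch point of a generic structure can be moved along any compact geodesic segment of $\HH$ along which the positions remain generic.
\end{cor}
\begin{proof}
A movement of length $s$ increases the maximal distance to the set of branch points by at most $s$. So the diameter stays bounded as long as the movement is defined. By Proposition~\ref{prop:charts}, at each time the structure lies in the core of one of finitely many charts. There, the movement continues for a definite length.
\end{proof}

\subsection{From bounded diameter to algebraicity}\label{sec:bishop}
We use two classical extension theorems. Let $\M_g^*\subset\mathbb P^N$ be the Satake compactification of $\M_g$.
\begin{itemize}
\item (Borel~\cite{borel}, applied to Jacobians.) For a holomorphic family of smooth curves with level-$3$ structure over $(\mathbb D^*)^a\times\mathbb D^b$, the map to $\M_g$ extends to a holomorphic map $\mathbb D^{a+b}\to\M_g^*$.
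\item (Bishop~\cite{bishop}.) If $E\subset\mathbb P^N$ is analytic and $A\subset\mathbb P^N\setminus E$ is closed and analytic, of pure dimension and finite volume, then the closure of $A$ is analytic.
\end{itemize}

\begin{thm}\label{thm:algebraic}
If the generic structures in $\hol^{-1}([\rho])$ have bounded diameter, then the image $A$ of $\Lambda_\rho$ in $\M_g$ is a closed algebraic subvariety.
\end{thm}
\begin{proof}
By Fact~\ref{fact:locally-finite} and the theorems of Bishop and Chow, it suffices to show that $A$ has finite Fubini--Study volume. Non-generic structures contribute no volume. By Proposition~\ref{prop:charts}, we only need to consider the core of one Hurwitz chart.

Blow up $\Delta$ so that the preimage of $\Theta$ has normal crossings. The preimage of $\overline{\Delta'}$ is compact, and each of its points has a neighborhood in which the complement of this divisor is $(\mathbb D^*)^a\times\mathbb D^b$. After extracting roots of the first $a$ coordinates, the covering $U$ becomes trivial and the family acquires a level-$3$ structure. On each sheet, the map to $\M_g^*$ extends by Borel's theorem. Its volume is therefore finite on a smaller neighborhood, and finitely many such neighborhoods suffice.
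\end{proof}

\subsection{Bounding the diameter}\label{sec:diameter}
Call a point \emph{clear} if it is at distance at least $1$ from all branch points. Given structures $X_k$, we call a sequence $x_k\in X_k$ \emph{cuspidal} if each $x_k$ is clear and the length of the shortest essential loop $c_k$ at $x_k$ tends to $0$.

\begin{lem}\label{lem:cuspidal}
If the diameter of $X_k$ tends to infinity, then there is a cuspidal sequence. Along any cuspidal sequence, the holonomy of $c_k$ is eventually non-trivial, with trace tending to $\pm2$.
\end{lem}
\begin{proof}
Pick points at spacing $2$ on a long minimizing geodesic. All but at most $n$ of them are clear, and their unit balls are disjoint. Since the total area is $2\pi e$, some clear point has a unit ball of small area, and hence a short essential loop.

The unit ball around a lift of a clear point develops isometrically. So the holonomy of $c_k$ moves the center of the developed ball by a small positive amount. It fixes no point within distance $1/2$ of that center, because deck transformations act freely. Its trace is therefore close to $\pm2$.
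\end{proof}

Since the loops $c_k$ are simple, we obtain the following.

\begin{prop}\label{prop:diam-gap}
If $\rho$ has a gap, then the diameter is bounded on $\hol^{-1}([\rho])$.\qed
\end{prop}

A discrete spectrum allows parabolic curves a priori, and ruling out the corresponding long tubes takes more work.

\begin{prop}\label{prop:diam-spectrum}
If $\mathcal T(\rho)$ is discrete and $n\geq2$, then the generic structures in $\hol^{-1}([\rho])$ have bounded diameter.
\end{prop}
\begin{proof}
Suppose that generic structures $X_k$ have diameter tending to infinity. By Lemma~\ref{lem:cuspidal}, there is a cuspidal sequence, and along any such sequence the holonomy of $c_k$ is eventually parabolic. Let $\xi_k$ be its fixed point. We call a sequence $x_k\in X_k$ \emph{thin} if the area of $B(x_k,D)$ tends to $0$ for every $D$.

\begin{claim}\label{claim:affine}
Let $(x_k)$ be cuspidal. For every $D$ and all large $k$, the holonomy of every loop at $x_k$ in $B(x_k,D)$ fixes $\xi_k$. Moreover, $(x_k)$ is thin.
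\end{claim}
\begin{proof}
Choose a finite geodesic graph in $B(x_k,D+1)$ that contains $c_k$ and carries all loops of $B(x_k,D)$. Adding minimizing segments, we arrange that each of its points is within $D+2$ of $x_k$ along the graph. Take a shortest-path spanning tree that contains all of $c_k$ but one edge. The edges outside the tree give generating loops of bounded length. Once the tree is collapsed, these loops are simple and meet only at $x_k$, and $c_k$ is one of them. If $h$ is another, then $h$ and one of $hc_k^{\pm1}$ represent simple closed curves.

Normalize so that $x_k$ develops to $i$ and $\xi_k=\infty$. Then $c_k$ acts as $z\mapsto z+s_k$ with $0\neq s_k\to0$, the matrix of $h$ is bounded, and
\begin{equation}\label{eq:trace}
\Tr(hc_k^{\pm1})=\Tr(h)\pm s_kh_{21}.
\end{equation}
Both traces belong to a fixed finite set. So $h_{21}=0$ for large $k$, which means that $h$ fixes $\xi_k$.

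The unit vector field $V$ pointing to $\xi_k$ is thus well defined on $B(x_k,D+T)$, away from the branch points, for any fixed $T$ and large $k$. The time-$T$ flow of $-V$ is defined almost everywhere on $B(x_k,D)$, is injective, and multiplies area by $\exp(T)$. Hence this ball has area at most $2\pi e\exp(-T)$.
\end{proof}

Conversely, a thin sequence of clear points is cuspidal, and every thin sequence is within distance $2n$ of a cuspidal one. So $V$ is defined on bounded neighborhoods of thin sequences. It is unique there, because the local holonomy contains a parabolic element. Through each point of a cuspidal sequence passes a short closed horocycle orthogonal to $V$. The flow of $V$ shrinks this horocycle exponentially as long as it stays clear. Since $X_k$ is compact, \emph{the horocycle eventually comes within distance $2$ of a branch point}, and that branch point is thin.

\begin{claim}
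We may assume that two thin branch points are at distance at most $10$.
\end{claim}
\begin{proof}
We have found a branch point $p_1$ within distance $2$ of a cuspidal sequence. Let $p_2$ be the closest other branch point, and suppose that its distance $d$ to $p_1$ exceeds $10$. Move $p_2$ towards $p_1$ along a minimizing segment, by a length $d-10$. After an arbitrarily small initial perturbation of $X_k$, the positions stay generic along the way, because only countably many points of $\HH$ must be avoided. So Corollary~\ref{cor:move} applies. After a movement of length $s$, the open ball $B(p_1,d-s)$ is untouched and $p_2$ lies on its boundary. Our sequence therefore remains cuspidal, and Claim~\ref{claim:affine} shows that $p_1$ and $p_2$ are thin.
\end{proof}

Passing to a subsequence, we assume that each branch point is thin or has no thin subsequence. Let $P$ be the set of thin ones. The distance from $P$ to the others tends to infinity. We now fix a large $k$.

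\begin{claim}
There is a connected subsurface $R$ with $\chi(R)\leq-2$, bounded by closed horocycles, on which $V$ is defined and points inwards along the boundary.
\end{claim}
\begin{proof}
Every point at distance between $20$ and $22$ from $P$ lies on a short closed horocycle. By compactness, finitely many of these horocycles separate $B(P,19)$ from the complement of $B(P,23)$. Let $R_0$ be the closure of the union of the complementary regions meeting $P$. If $V$ points out of $R_0$ along a boundary horocycle, flow this horocycle. It must approach $P$, so it sweeps out an annulus that ends on another boundary horocycle of $R_0$. Add all these annuli to $R_0$, and let $R$ be the component containing $p_1$ and $p_2$. Since $V$ has index $-1$ at each branch point, the Poincar\'e--Hopf formula gives $\chi(R)\leq-2$.
\end{proof}

The holonomy of $R$ fixes a point $\xi$ at infinity, so $\partial R\neq\emptyset$. It contains a hyperbolic element. Otherwise, the height towards $\xi$ would be a function on $R$ with an interior maximum, whereas $\dev$ is open. Thus the logarithm of the derivative at $\xi$ is a non-zero character of $\pi_1R$ which vanishes on the boundary curves.

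Let $d$ be a boundary curve of $R$. We can find disjoint simple closed curves $a$ and $c$ in $R$, with hyperbolic and parabolic holonomy respectively, and a simple arc from $d$ to $c$ that crosses $a$ once. If $R$ has a second boundary curve, take it as $c$, and take for $a$ a non-separating curve on which the character is non-zero. Otherwise, $R$ has genus at least $2$. Choose standard generators $a_i,b_i$ so that the character is non-zero on every $a_i$. Since $d$ has non-trivial holonomy, so does some $c=[a_i,b_i]$, and we take $a=a_j$ with $j\neq i$.

Let $Y$ be the component of the complement of $R$ adjacent to $d$. Its holonomy, based on $d$, does not fix $\xi$. If it did, $V$ would extend to $Y$ with divergence $-1$ while pointing outwards along all of $\partial Y$, contradicting the divergence theorem. So some simple loop $h$ in $Y$, based at the start of our arc, does not fix $\xi$.

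Twist the arc $m$ times around $a$, and use it to form the band sum of $h$ and $c$. This is a simple closed curve representing $ha^mc^{\pm1}a^{-m}$. With $\xi=\infty$, the computation~\eqref{eq:trace} shows that its trace is $\Tr(h)+\lambda^ms\,h_{21}$, where $0<\lambda\neq1$ and $s\,h_{21}\neq0$. These traces accumulate at $\Tr(h)$, which contradicts the discreteness of $\mathcal T(\rho)$.
\end{proof}

Theorem~\ref{thm:C} follows from Lemma~\ref{lem:closed}, Theorem~\ref{thm:algebraic}, and Propositions~\ref{prop:diam-gap} and~\ref{prop:diam-spectrum}.

\section{From algebraic leaves to discrete groups}\label{sec:discreteness}
\subsection{Overview}
In Sections~\ref{sec:family}--\ref{sec:polydisk}, we assume that $n\geq1$, that the orbit of $[\rho]$ is closed, and that the image of $\Lambda_\rho$ in $\M_g$ is non-empty and algebraic. Like Hu and Zuo~\cite{hu-zuo}, we apply the following classification.

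\begin{thm}[{\cite{corlette-simpson}, \cite[Corollary~B]{lpt}}]\label{thm:cs}
Let $\U$ be a quasi-projective manifold. The projectivization of a Zariski dense representation $\pi_1\U\to\mathrm{SL}_2\C$ is the pull-back, by a morphism, of either a representation of the fundamental group of an orbicurve, or a tautological representation of a polydisk Shimura modular orbifold $\HH^r/\Gamma_0$.
\end{thm}

Here $\Gamma_0$ is an irreducible arithmetic lattice in $G^r$. Its projections to the factors are Galois conjugates of each other, up to conjugation in $\mathrm{PSL}_2\C$, and their Galois conjugates are the \emph{tautological representations}.

\subsection{The universal family}\label{sec:family}
Let $B$ be the smooth locus of an irreducible component of the image of $\Lambda_\rho$ in the moduli space of curves with level-$3$ structure. It is quasi-projective of dimension $n$, and it carries a family of curves $\U\to B$. By analytic continuation, a suitable lift $\widetilde B\to\Teich(S)$ takes values in $\Lambda_\rho$. Its image then lies in $\Lambda_{\rho'}$ for every $[\rho']$ in the orbit of $[\rho]$ under the monodromy of $B$. This orbit is finite by Fact~\ref{fact:locally-finite}, so after replacing $B$ by a finite cover we may assume that the monodromy fixes $[\rho]$.

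Now $\pi$ is a normal subgroup of $\Pi=\pi_1\U$, and $\Gamma$ has trivial centralizer. So $\rho$ extends to $\hat\rho\colon\Pi\to G$ by the rule $\rho(x\gamma x^{-1})=\hat\rho(x)\rho(\gamma)\hat\rho(x)^{-1}$. By Selberg's lemma, $\hat\rho$ lifts to $\mathrm{SL}_2\R$ on a normal subgroup $\Pi'$ of finite index. We apply Theorem~\ref{thm:cs} to the corresponding cover $\U'$.

We fix a small open set of $\widetilde B$ on which the positions $z=(z_1,\dots,z_n)$ are coordinates. We write $X_z$ for the fibers of $\U$ over it, and $f$ for their developing maps, seen as one holomorphic map.

\subsection{The orbicurve case}
\begin{lem}\label{lem:curve}
If the restriction of $\hat\rho$ to a finite cover of $\U$ factors through an orbicurve, then $\Gamma$ is discrete.
\end{lem}
\begin{proof}
Passing to finite covers, we have a morphism $\phi$ to a smooth curve $C$, surjective on fundamental groups, and a representation $\rho_C\colon\pi_1C\to G$ that pulls back to $\hat\rho$. The morphism is non-constant on the compact curves covering the $X_z$, so $C$ is compact. Let $k\colon\widetilde C\to\HH$ be the $\rho_C$-equivariant harmonic map. Uniqueness of harmonic maps gives $f=k\circ\tilde\phi$ on each $\widetilde X_z$. Hence $k$ is holomorphic.

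The map $\tilde\phi\colon\widetilde X_z\to\widetilde C$ is surjective. A critical value of $k$ would therefore belong to $\bigcup_i\Gamma z_i$ for every $z$, which fails for general $z$. So $k$ is a local isometry for a complete metric on $\widetilde C$, hence an isomorphism. Thus $\rho_C$ is Fuchsian, and its image contains a finite-index subgroup of $\Gamma$.
\end{proof}

\subsection{The polydisk case}\label{sec:polydisk}
Suppose now that $\hat\rho$ comes from a morphism $\U'\to\HH^r/\Gamma_0$. Let $h\colon\widetilde\U\to\HH$ be one coordinate of its lift. It is $\Pi'$-equivariant under a representation $\eta\colon\Pi\to\mathrm{PSL}_2\C$ that is conjugate to a Galois conjugate of $\hat\rho$.

The group $\eta(\pi)$ normalizes the non-elementary group $\eta(\pi\cap\Pi')\subset G$, so it lies in $\mathrm{PGL}_2\R$ and acts on $\HH$ by isometries. By uniqueness of harmonic maps, $h$ is equivariant under all of $\pi$ on each fiber. As $h$ is holomorphic and non-constant on fibers, $\eta(\pi)\subset G$, and the line bundle $h^*T_\HH$ on $X_z$ has degree $-\eu(\eta|_\pi)\leq-1$.

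Let $\partial_i$ be the meromorphic vector field that lifts $\partial/\partial z_i$ and annihilates $f$. It is invariant under $\pi$. Near $\tilde p_i$, in a fiber coordinate $\zeta$ with $f=z_i+\zeta^2$, we have
\begin{equation}\label{eq:lift}
\partial_i=\frac{\partial}{\partial z_i}-\frac1{2\zeta}\frac{\partial}{\partial\zeta},
\end{equation}
and $\partial_i$ is holomorphic away from the lifts of $p_i$. So $u_i=\partial_ih$ is a section of $h^*T_\HH$ over $X_z$ with at most a simple pole at $p_i$. Comparing degrees gives
\begin{equation}\label{eq:degree}
u_i\neq0\text{ on }X_z\quad\Longrightarrow\quad h^*T_\HH\cong\mathcal O(-p_i).
\end{equation}

\begin{lem}\label{lem:vanishing}
If $n\geq2$, then every $u_i$ vanishes identically.
\end{lem}
\begin{proof}
Distinct points of $X_z$ are not linearly equivalent. By~\eqref{eq:degree}, at most one $u_i$ is not identically zero. Suppose that it is $u_2$, and fix a generic $X_z$ on which $u_2\neq0$.

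Since $u_1\equiv0$, the map $h$ is constant on the curves $z_1+\zeta^2=\text{constant}$ near $\tilde p_1$. Hence the germ $s(\zeta)=-\zeta$ satisfies $f\circ s=f$ and $h\circ s=h$. Choose a path from a point near $\tilde p_1$ to $\tilde p_2$ whose image avoids the critical values of $f$, except at its end. Since $\widetilde X_z$ is complete, $s$ continues analytically along this path and tends to a point $y$ with $f(y)=z_2$. Both identities persist.

If $y$ is a regular point, then $h=h\circ s$ is a holomorphic function of $f$ near $\tilde p_2$. If $y$ is a branch point, then $y=\gamma\tilde p_2$ with $\gamma\in\ker\rho$ by genericity, and $\eta(\gamma)=1$ as well. Near $\tilde p_2$, the map $\gamma^{-1}s$ is then the identity or the local involution. It is not the identity, since the initial germ is not a deck transformation. So $h$ is even near $\tilde p_2$ in both cases. By~\eqref{eq:lift}, $u_2$ has no pole, which is impossible for a non-zero section of a line bundle of negative degree.
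\end{proof}

If all the $u_i$ vanish for every coordinate $h$, then these coordinates are locally functions of $f$. The morphism $\U'\to\HH^r/\Gamma_0$ then has rank at most one. After passing to a torsion-free subgroup of finite index in $\Gamma_0$, it factors through the normalization of a curve, and Lemma~\ref{lem:curve} applies. We have proved the following.

\begin{prop}\label{prop:dichotomy}
If $\Gamma$ is not discrete, then $n=1$, the polydisk case holds with $r\geq2$, and $h^*T_\HH\cong\mathcal O(-p_1)$ on a general $X_z$ for some coordinate $h$.\qed
\end{prop}

\subsection{Proofs of the main theorems}\label{sec:conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $\Gamma$ is discrete, it is a cocompact lattice. Its set of traces is then discrete and it has no parabolic element. With Lemma~\ref{lem:closed}, this gives (2) and (3).

Conversely, assume (2) or (3), so that the orbit is closed, and suppose that $\Gamma$ is dense. The leaf of $\rho$ is non-empty by Theorem~\ref{thm:geometrization}, and its image in $\M_g$ is algebraic by Theorem~\ref{thm:C}. Since $n\geq2$, this contradicts Proposition~\ref{prop:dichotomy}.
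\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorems~\ref{thm:geometrization} and~\ref{thm:C}, Proposition~\ref{prop:dichotomy} applies again. A finite-index subgroup of $\Gamma$ lies in a non-compact tautological image of $\Gamma_0$, and the Galois conjugate $\eta|_\pi$ has Euler number $1$.

Suppose that $g=2$. The map $h$ defines a branched hyperbolic structure on $X_z$ with one branch point $q$, and $K_{X_z}(-q)\cong\mathcal O(p_1)$. So $q$ is the image of $p_1$ by the hyperelliptic involution $\iota$. A structure is determined by its Riemann surface and its branch divisor. Hence the structure defined by $h$ is the pull-back by $\iota$ of the one defined by $f$, and $[\eta|_\pi]=\iota\cdot[\rho]$.
\end{proof}

\end{document}
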